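# Non-polynomial cohomological rank functions and the failure of coherence for noncommutative complex tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every product of three complex elliptic curves, and for every real quadratic irrational θ, we construct a vector bundle whose cohomological rank function has infinitely many critical points accumulating at θ. This answers questions of Jiang–Pareschi and Barja–Pardini–Stoppino in the negative. It also disproves, in every dimension at least three, Polishchuk's conjecture that each real Néron–Severi class defines a t-structure. The dimension is optimal. Separately, we solve Okuda's Oka coherence problem: the structure sheaf of his noncommutative complex torus is coherent exactly at roots of unity.

## 1. Introduction

### Previous results

Okuda [Ok] defines a noncommutative complex torus using a sheaf of algebras $\mathcal O_{\mathsf T_\lambda}$ on $\mathbb R^g$, where $\lambda\in H^2(\mathbb Z^g,U(1))$. For $\lambda$ of finite order he proves that this sheaf is coherent and establishes a Fourier–Mukai equivalence. He asks whether coherence holds for all $\lambda$.

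For Dolbeault models of noncommutative tori, Fourier–Mukai dualities at the derived level are available [Bl, AB, ACHRW]. A basic remaining question is whether an *abelian* category of coherent sheaves underlies such a derived category. In dimension one it does: holomorphic bundles on a noncommutative torus form the heart of a t-structure on the derived category of an elliptic curve [PS, Po1].

Polishchuk has formulated the higher-dimensional problem algebraically. Let $X$ be an abelian variety and $\beta\in\mathrm{NS}(X)_{\mathbb R}$. Let $\mathcal U_\beta\subset D^b(X)$ be generated, under extensions, $[1]$ and direct summands, by the simple semihomogeneous bundles of slope $D$ with $D-\beta$ ample.

**Conjecture** [Po2, §3.1]. *$\mathcal U_\beta$ is the aisle of a bounded t-structure.*

The numerical counterpart is an older problem. For a polarized complex abelian variety $(X,L)$ of dimension $g$ and $\mathcal M\in D^b(X)$, the *cohomological rank functions* are
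$$h^i_{\mathcal M}(a/b)=b^{-2g}\dim H^i\bigl(X,[b]^*\mathcal M\otimes L^{ab}\otimes\alpha\bigr),\qquad \alpha\in\mathrm{Pic}^0X\text{ general}.$$
Jiang and Pareschi [JP, Theorem A] proved that these functions extend continuously to $\mathbb R$ and are polynomial, of degree at most $g$, on a left and a right neighbourhood of each rational number. A *critical point* is a point near which the function is not smooth. They expected the functions to be piecewise polynomial, with no accumulation of critical points [JP, Remark 2.8]. Barja, Pardini and Stoppino had asked the same for line bundles on irregular varieties [BPS, Question 7.7].

The best previous results are positive and concern surfaces. Polishchuk [Po2] proved his conjecture for $g=2$. He and, independently, Lahoz [La] proved piecewise polynomiality for $g=2$.

### New results

**Theorem A.** *Let $X=E_1\times E_2\times E_3$ be a product of complex elliptic curves with its product principal polarization $L$. Let $\theta$ be a real quadratic irrational. There are a vector bundle $\mathcal V$ on $X$, a real polynomial $p$ and a constant $c>0$ such that*
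$$c\,\varepsilon^{3/2}\ \le\ h^0_{\mathcal V}(\theta-\varepsilon)-p(\varepsilon)\ =\ o(\varepsilon)\qquad(\varepsilon\downarrow0).$$
*In particular, $h^0_{\mathcal V}$ is not polynomial on any left neighbourhood of $\theta$, and its critical points accumulate at $\theta$.*

The last sentence follows from the estimate. A polynomial that is $o(\varepsilon)$ is $O(\varepsilon^2)$. Also, on an interval where $h^0_{\mathcal V}$ is smooth, its fourth derivative vanishes on a dense set, so it is polynomial there.

**Corollary B.**

1. *Let $(X',H)$ be a polarized complex abelian variety containing an abelian subvariety isogenous to a product of three elliptic curves. For every real quadratic irrational $\theta$, some coherent sheaf on $X'$ has a rank function whose critical points accumulate at $\theta$. Moreover, $\mathcal U_{\theta H}$ is not the aisle of a bounded t-structure.*
2. *There are a smooth projective threefold $Y$, a generically finite map $Y\to X$, and a line bundle on $Y$ whose continuous rank function, in the sense of [BPS], is not piecewise polynomial.*

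Thus Polishchuk's conjecture and piecewise polynomiality each hold for all complex abelian varieties of dimension $g$ if and only if $g\le2$. We make no claim about simple abelian varieties or non-quadratic $\theta$.

Okuda's local question has the following answer, whose proof is independent of Theorem A.

**Theorem C.** *The sheaf $\mathcal O_{\mathsf T_\lambda}$ is coherent if and only if $\lambda$ has finite order.*

### Idea of the proof of Theorem A

We work with three copies of a wild star quiver. The diagonal bimodule can be placed in factors $1,2$ or in factors $2,3$. Repeated mutation through the two resulting subcategories never terminates: each step produces an Auslander–Reiten translate of the previous layer. A suitable morphism sees all the layers in the limit $x\to\theta$, but only finitely many at each $x<\theta$. The missing layers produce the term $\varepsilon^{3/2}$.

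In §§2–5, modules are finite-dimensional, tensor products are derived, and $^*$ denotes the linear dual. All functors and natural transformations come from kernels, so cones are functorial. We write $\operatorname{fib}=\operatorname{Cone}[-1]$.

## 2. The star quiver

Fix $\theta$. Choose a unit $\rho\in\mathbb Q(\theta)$ of norm one with $0<\rho<1$, and put
$$n=\rho+\rho^{-1}+2,\qquad \mu_\infty=1+\rho .$$
Then $n\ge5$ is an integer, and
$$\mu_\infty^2-n\mu_\infty+n=0,\qquad 1<\mu_\infty<\frac{n-2}{n-3}<\frac n{n-2}.\tag{1}$$

Let $\Lambda$ be the path algebra whose left modules are diagrams $V=(V_i\to V_0)_{1\le i\le n}$. It is wild hereditary. Its indecomposable projectives $P_v$ satisfy $\operatorname{Hom}(P_v,V)=V_v$. Let $\mathcal C=D^b(\Lambda\text{-mod})$, let $S=\Lambda^*\otimes_\Lambda-$ be its Serre functor, and put $\tau=S[-1]$.

We use the following standard facts [ASS, Ha].

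- Every object of $\mathcal C$ is a sum of shifted modules.
- An indecomposable module is preprojective ($\tau^{-m}P_v$), preinjective ($\tau^mSP_v$), or regular. In the first two cases we call $m\ge0$ its *depth*. The functors $\tau^{\pm1}$ preserve regular modules.
- There are no nonzero maps from preinjective to regular modules, or from either kind to preprojective modules.
- Nonzero maps between indecomposable preprojectives do not decrease depth. Between indecomposable preinjectives they do not increase it.

We also use **Kerner's lemma** [Ke]: *if $Y,Z$ are regular modules over a connected wild hereditary algebra, then $\operatorname{Hom}(\tau^mY,Z)=0$ for $m\gg0$.*

### Slopes

Put $r(V)=\dim V_0$, $d(V)=\sum_{i\ge1}\dim V_i$ and $\mu=d/r$. On dimension vectors, $\tau^{-1}$ acts by
$$a_i'=a_0-a_i\quad(i\geq1),\qquad a_0'=\sum_{i\geq 1} a_i'-a_0.$$
It multiplies $\mu_\infty r-d$ by $\rho$, multiplies $(n-\mu_\infty)r-d$ by $\rho^{-1}$, and changes the sign of $a_i-a_j$ for $i,j\ge1$.

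Consequently, indecomposable preprojectives have $\mu<\mu_\infty$, and they satisfy
$$\dim V_i/\dim V_0\longrightarrow\mu_\infty/n\quad\text{as the depth tends to infinity}.\tag{2}$$
Indecomposable preinjectives have $\mu>n-\mu_\infty$. The invariants $(r_m,d_m)$ of $\tau^{-m}P_3$ satisfy
$$\mu_\infty r_m-d_m=\rho^{m+1},\qquad r_m=\frac{\rho^{-m-1}-\rho^{m+1}}{\rho^{-1}-\rho}\ge\rho^{-m}.\tag{3}$$

A module with no simple injective summand has injective structure maps. In that case we regard the $V_i$ as subspaces of $V_0$.

For $I\subset\{1,\dots,n\}$ with $|I|\ge2$, define two indecomposable modules:

- $Y_I$ is the cokernel of the diagonal map $P_0\to\bigoplus_{i\in I}P_i$. Its slope is $|I|/(|I|-1)$.
- $Z_I$ has $\mathbb C$ at the vertices of $\{0\}\cup I$, identity maps, and zero elsewhere. Its slope is $|I|$.

By (1), $Y_I$ is regular for $2\le|I|\le n-2$, and $Z_I$ is regular for $|I|=2,3$. Also $Y_{\{1,\dots,n\}}=\tau^{-1}P_0$, and $Z_I$ is preinjective of depth one for $|I|=n-1$. Since $\operatorname{Hom}(Y_I,V)=\ker(\bigoplus_{i\in I}V_i\to V_0)$, we obtain:
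$$\bigoplus_{i\in I}V_i\to V_0\text{ is injective if }V\text{ is preprojective and }|I|\le n-2.\tag{4}$$

### The key lemma

Call $C\in\mathcal C$ *basic* if it is a preprojective module, or if $C=Y[-1]$ for a module $Y$ without preprojective summands. Put
$$\mathcal T=\{C\in\mathcal C:\operatorname{Hom}^{<0}(C,V)=0\text{ for all preprojective }V\}.$$
The objects of $\mathcal T$ are exactly the sums of nonnegative shifts of basic objects. Aisles of this kind appear in [Mi].

**Lemma 1.** *Let $A$ be preprojective and $C$ basic. If $l$ is sufficiently large and $U=\tau^{-l}\Lambda$, then for every preprojective $V$ the map*
$$\operatorname{Hom}(C,A)\otimes\operatorname{Hom}(U,V)\to\operatorname{Hom}_{\mathbb C}\bigl(\operatorname{Hom}(A,U),\operatorname{Hom}(C,V)\bigr),\qquad e\otimes f\mapsto(a\mapsto fae),$$
*is injective.*

*Proof.* Write $Z=Z_{\{1,2\}}$, and let $\iota$ span $\operatorname{Hom}(P_0,Z)$.

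*Step 1. There is $l_0$ with the following property. If $k>l_0$, $V$ is preprojective and $f:\tau^{-k}\Lambda\to V$ is nonzero, then $vfu\neq0$ for some $u:P_0\to\tau^{-k}\Lambda$ and $v:V\to Z$.*

Define a submodule $K\subset V$ by $K_0=\sum_{j\ge3}V_j$ and $K_i=V_i\cap K_0$. It is preprojective, and each indecomposable summand $K'$ satisfies $K'_0=\sum_{j\ge3}K'_j$. Since $(n-2)\mu_\infty/n<1$, (2) bounds the depth of $K'$ by a constant $l_0$ independent of $V$.

For $k>l_0$, the map $f$ therefore does not factor through $K$. So its image at the vertex $0$ is not contained in $K_0$. Since $\operatorname{Hom}(V,Z)=(V_0/K_0)^*$, this proves the claim.

*Step 2. Let $m\gg0$ and $e:\tau^mC\to\tau^mA$. If $\iota ae=0$ for all $a:\tau^mA\to P_0$, then $e=0$.*

For $m\gg0$, both $G=S\tau^mC$ and $G'=S\tau^mA$ are modules with injective structure maps, and $G'$ is preinjective with all summands of depth at least two. Hence
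$$\bigcap_{i\in I}G'_i=\operatorname{Hom}(Z_I,G')=0\qquad(|I|=n-1).$$
For $|I|=3$ and $m\gg0$ we also have $\operatorname{Ext}^1(Z_I,G)=\operatorname{Hom}(G,\tau Z_I)^*=0$. Indeed, $G$ has no preprojective summand, and Kerner's lemma applies to its regular part. This vanishing says that $G_0\to\bigoplus_{i\in I}G_0/G_i$ is onto. In particular,
$$G_0=G_1+G_2,\qquad G_0=(G_1\cap G_2)+G_j\quad(j\ge3).$$

By Serre duality, the hypothesis says that $S(e)\,b\,\iota=0$ for all $b:Z\to G$. That is, $S(e)$ kills $G_1\cap G_2$. It therefore maps $G_0$ into $\bigcap_{j\ge3}G'_j$. It then maps $G_1$ into $\bigcap_{j\ne2}G'_j=0$, and likewise kills $G_2$. Thus $S(e)=0$.

*Step 3.* Fix $m$ as in Step 2 and let $l>m+l_0$. We may assume that $V$ is indecomposable of depth at least $l$, since otherwise $\operatorname{Hom}(U,V)=0$.

Suppose that $\sum e_s\otimes f_s$ lies in the kernel, with the $e_s$ linearly independent and $f_1\neq0$. Apply $\tau^m$ to all objects and maps, keeping the names $e_s,f_s$. Step 1 gives $u,v$ such that $vf_su=c_s\iota$, with scalars $c_s$ and $c_1\ne0$. Then $e=\sum c_se_s$ is nonzero, while
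$$\iota ae=v\sum_s f_s(ua)e_s=0\qquad\text{for all }a:\tau^mA\to P_0.$$
This contradicts Step 2. ∎

## 3. An infinite sequence of mutations

Let $\mathcal C^\circ$ be the bounded derived category of right modules. For $A\in\mathcal C$ put $A^\vee=\operatorname{RHom}(A,\Lambda)$, so that $A^\vee\otimes_\Lambda U=\operatorname{RHom}(A,U)$. On $\mathcal C^\circ$ put $\tau=-\otimes_\Lambda\Lambda^*[-1]$. Then
$$\tau(A^\vee)=(\tau^{-1}A)^\vee,\qquad \tau G\otimes_\Lambda U=G\otimes_\Lambda\tau U .$$

Let $\mathcal D$ be the bounded derived category of vector spaces with three commuting $\Lambda$-actions: a right, a left and a right action, in this order. Define $j_1,j_2:\mathcal C^\circ\to\mathcal D$ by
$$j_1G=\Lambda_{12}\boxtimes G,\qquad j_2G=G\boxtimes\Lambda_{23}.$$
The subscripts indicate which two actions are carried by the bimodule $\Lambda$.

By tensor–Hom adjunction, $j_a$ has a left adjoint $q_a$. It tensors with the bimodule $\Lambda^*$ along the same two actions. In particular,
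$$q_1(A^\vee\boxtimes C\boxtimes G)=\operatorname{RHom}(A,SC)\otimes G=\operatorname{RHom}(C,A)^*\otimes G.\tag{5}$$

The standard bimodule resolution is
$$0\to\bigoplus_{i\ge1}P_i^\vee\boxtimes P_0\to\bigoplus_{v\geq 0}P_v^\vee\boxtimes P_v\to\Lambda\to0.\tag{6}$$
It identifies the derived endomorphisms of the bimodule $\Lambda$ with the cochains of the underlying tree, and hence with $\mathbb C$. So each $j_a$ is fully faithful. Directly from the definitions,
$$q_1j_2\cong q_2j_1\cong-\otimes_\Lambda\Lambda^*=\tau[1].$$

Define
$$J(G_1,G_2)=j_1G_1\oplus j_2G_2,\qquad Q=(q_1,q_2),\qquad\sigma(G_1,G_2)=(\tau G_2,\tau G_1).$$
Then $Q$ is left adjoint to $J$. We have $QJ=\mathrm{id}\oplus\sigma[1]$, and the counit is the first projection. Put
$$R=\operatorname{fib}(\mathrm{id}\to JQ).$$
By the triangle identities, the units $J\to JQJ$ and $Q\to QJQ$ are split injections with cones $J\sigma[1]$ and $\sigma Q[1]$. Therefore
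$$RJ\cong J\sigma,\qquad QR\cong\sigma Q.\tag{7}$$
Let $\Sigma_k=\operatorname{Cone}(R^k\to\mathrm{id})$. Since the cone of $R^{m+1}M\to R^mM$ is $JQR^mM$, (7) shows:
$$\Sigma_kM\text{ is an iterated extension of the objects }J\sigma^mQM,\quad0\le m<k.\tag{8}$$

Let $\mathcal U\subset\mathcal D$ be generated, under extensions, $[1]$ and summands, by the objects $A^\vee\boxtimes C\boxtimes A'^\vee$ with $A,A'$ preprojective and $C$ basic.

**Proposition 2.** *$R\,\mathcal U\subset\mathcal U$.*

*Proof.* We begin with a criterion. Let $K$ be a bounded complex of bimodules. Apply $K\otimes_\Lambda\tau^{-l}(-)$ to the left module structure in (6), and $\tau^l$ to the right module structure. This writes $K$ as the cone of a map between sums of objects
$$(\tau^{-l}P_v)^\vee\boxtimes(K\otimes_\Lambda\tau^{-l}P_w).$$
Hence, if $K\otimes_\Lambda\tau^{-l}\Lambda\in\mathcal T$ for some $l\ge0$, then $K\boxtimes A'^\vee\in\mathcal U$ for every preprojective $A'$.

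Put $R_a=\operatorname{fib}(\mathrm{id}\to j_aq_a)$. By (5), $R_1$ sends a generator $A^\vee\boxtimes C\boxtimes A'^\vee$ to $K\boxtimes A'^\vee$, where
$$K=\operatorname{fib}\bigl(A^\vee\boxtimes C\to\operatorname{RHom}(C,A)^*\otimes\Lambda\bigr).$$
Take $U=\tau^{-l}\Lambda$, with $l$ so large that Lemma 1 applies and $\operatorname{Ext}^1(A,U)=0$. For preprojective $V$, the complex $\operatorname{RHom}(K\otimes_\Lambda U,V)$ is the cone of
$$\operatorname{RHom}(C,A)\otimes\operatorname{RHom}(U,V)\to\operatorname{Hom}(A,U)^*\otimes\operatorname{RHom}(C,V).$$
Both sides have cohomology in degrees $\ge0$. The map on $H^0$ is the injection of Lemma 1. So the cone also has cohomology in degrees $\ge0$, which means that $K\otimes_\Lambda U\in\mathcal T$. Thus $R_1$ preserves $\mathcal U$. By symmetry, so does $R_2$.

Finally, $RM$ is the fibre of the composite
$$R_1M\to j_2q_2R_1M\to j_2q_2M.$$
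The octahedral axiom gives a triangle $R_2R_1M\to RM\to j_2\tau q_1M$. The functor $j_2\tau q_1$ preserves $\mathcal U$ by (5) and (6), because $\operatorname{RHom}(C,A)^*$ lies in degrees $\le0$. ∎

## 4. From the quiver to abelian threefolds

Let $E$ be an elliptic curve with distinct points $p_1,\dots,p_n$. Define $T:D^b(E)\to\mathcal C$ by
$$T\mathcal G=\bigl(R\Gamma(\mathcal G(-p_i))\to R\Gamma(\mathcal G)\bigr)_i .$$

**Lemma 3.** *Let $\mathcal G$ be a semistable bundle of slope $y>1$. Then $T\mathcal G$ is a module of dimension vector $\operatorname{rk}\mathcal G\cdot(y;y-1,\dots,y-1)$, and the following hold.*

1. *For an indecomposable preprojective $A$, the complex $\operatorname{RHom}(A,T\mathcal G)$ has Euler characteristic $\operatorname{rk}\mathcal G\cdot(r(A)y-d(A))$. It lies in degree $0$ if $\mu(A)<y$, and in degree $1$ if $\mu(A)>y$.*
2. *If $y<\mu_\infty$, then $T\mathcal G$ is preprojective.*
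3. *If a module $Y$ has no preprojective summand, there is $y_Y>\mu_\infty$ such that $\operatorname{Hom}(Y,T\mathcal G)=0$ whenever $y<y_Y$.*

*Proof.* The dimension vector comes from Riemann–Roch. We have $T=\operatorname{RHom}(\mathcal S,-)$, where $\mathcal S=\mathcal O\oplus\bigoplus_i\mathcal O(p_i)$. Its left adjoint is $A\mapsto\bar A=\mathcal S\otimes_\Lambda A$. For a module $A$, the complex $\bar A$ lies in degrees $-1,0$ and has rank $r(A)$ and degree $d(A)$.

The bimodule complex $\operatorname{RHom}(\mathcal S,\mathcal S)$ has $H^0=\Lambda$ and, by Serre duality, $H^1=\Lambda^*$. This gives triangles $A\to T\bar A\to\tau A$, and hence exact sequences
$$\operatorname{Hom}(Y,A)\to\operatorname{Hom}(\bar Y,\bar A)\to\operatorname{Ext}^1(A,Y)^*.\tag{9}$$

An indecomposable preprojective $A$ has $\operatorname{RHom}(A,A)=\mathbb C$. By (9), $\bar A$ has only scalar endomorphisms, so it is a shift of a stable sheaf. Its rank is positive, so it is a stable bundle of slope $\mu(A)$. Adjunction now gives assertion 1.

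If $y<\mu_\infty$, assertion 1 and the limit (2) show that $\operatorname{Hom}(\tau^{-m}\Lambda,T\mathcal G)=0$ for $m\gg0$. A non-preprojective indecomposable summand $Y$ would contribute $\tau^mY\ne0$ to this space. This proves assertion 2.

For $Y$ as in assertion 3, (9) gives $\operatorname{Hom}(\mathcal H^0\bar Y,\bar A)=0$ for every preprojective $A$. The slopes of the stable bundles $\bar A$ tend to $\mu_\infty$. By Riemann–Roch, all Harder–Narasimhan slopes of $\mathcal H^0\bar Y$ are therefore at least $\mu_\infty$. They are strictly larger because $\mu_\infty$ is irrational. Assertion 3 follows by adjunction. ∎

### Moving slopes

The following Fourier–Mukai functors between elliptic curves preserve semistability and act linearly on rank and degree:

- tensoring with a semistable bundle, which translates slopes by any prescribed rational number;
- pullback and pushforward by isogenies, which together scale slopes by any prescribed positive rational number;
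- the Poincaré transform, which acts on slopes by $x\mapsto-1/x$.

Write $\mathbb Q(\theta)=\mathbb Q(\sqrt D)$. The first two operations act transitively on the numbers $a+b\sqrt D$ with a given sign of $b\ne0$. The third sends $\sqrt D$ to $-\sqrt D/D$. So any irrational element of this field can be moved to $\mu_\infty$.

Choose such composites $\Psi_k$, starting from $E_k$ and including a shift if necessary. Choose $\Psi_1$ and $\Psi_3$ by the same numerical recipe, moving $\theta$ to $\mu_\infty$. Choose $\Psi_2$ moving $-\theta$ to $\mu_\infty$. Each $\Psi_k$ sends semistable bundles of nearby slopes to semistable bundles, and acts on slopes by an increasing fractional linear map.

### Test modules

Write $L=L_1\boxtimes L_2\boxtimes L_3$. For $x=a/b$ and $\alpha=(\alpha_k)\in\mathrm{Pic}^0X$, the bundle
$$\mathcal F_k=[b]_*(L_k^{ab}\otimes\alpha_k)$$
is semistable of rank $b^2$ and slope $x$. For $x$ slightly less than $\theta$, set
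$$U=T\Psi_1\mathcal F_1,\qquad V=T\Psi_2(\mathcal F_2^\vee),\qquad W=T\Psi_3\mathcal F_3 .$$

The three bundles to which $T$ is applied have slopes $y,y',y$ and ranks $b^2w,\,b^2w',\,b^2w$. Here $w,w',wy,w'y'$ are affine functions of $x$, and $w,w'$ are positive at $\theta$. Moreover,
$$1<y<\mu_\infty<y',\qquad\mu_\infty-y\asymp y'-\mu_\infty\asymp\theta-x,\tag{10}$$
where $\asymp$ means that the ratio is bounded above and below by positive constants.

From now on, $x$ is a rational number in a fixed small left neighbourhood of $\theta$. We exclude the discrete set of $x$ for which $y$ is the slope of an indecomposable preprojective.

For $M\in\mathcal D$, let $M(U,V,W)$ be the tensor product of $M$ with $U,V^*,W$ along its three actions. Each of $U,V^*,W$ has the form $R\Gamma(E_k,\mathcal K_k\otimes\mathcal F_k)$, for a fixed bounded complex $\mathcal K_k$ of coherent sheaves with a $\Lambda$-action. For $V^*$ this uses Serre duality. Tensoring $M$ with $\mathcal K_1\boxtimes\mathcal K_2\boxtimes\mathcal K_3$ along the three actions defines an exact functor
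$$\mathcal D\to D^b(X),\qquad M\mapsto\widetilde M.$$
The projection and Künneth formulas give
$$h^i_M(x):=h^i_{\widetilde M}(x)=b^{-6}\dim H^i\bigl(M(U,V,W)\bigr)\qquad(\alpha\text{ general}).$$

**Lemma 4.** *If $M\in\mathcal U$, then $h^i_M(x)=0$ for all $i>0$ and all $x$ sufficiently close to $\theta$.*

*Proof.* It suffices to treat a generator $A^\vee\boxtimes C\boxtimes A'^\vee$. Its value is
$$\operatorname{RHom}(A,U)\otimes\operatorname{RHom}(C,V)^*\otimes\operatorname{RHom}(A',W).$$
For $x$ near $\theta$, the outer factors lie in degree $0$ by Lemma 3(1). The middle factor lies in degrees $\le0$. This is clear if $C$ is a module, and follows from Lemma 3(3) if $C=Y[-1]$. ∎

By Lemma 3, $U$ and $W$ are preprojective, and $\operatorname{Ext}^1(U,V)=\operatorname{Ext}^1(W,V)=0$. Therefore
$$J(G_1,G_2)(U,V,W)=\operatorname{Hom}(U,V)^*\otimes(G_1\otimes_\Lambda W)\ \oplus\ \operatorname{Hom}(W,V)^*\otimes(G_2\otimes_\Lambda U).\tag{11}$$
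The Euler form of the quiver shows that both Hom spaces have dimension $b^4ww'(yy'-ny+n)$. Put
$$\delta(x)=w^2w'(yy'-ny+n)=w^2w'\bigl(y(y'-\mu_\infty)+(n-\mu_\infty)(\mu_\infty-y)\bigr).$$
Both $\delta$ and $\delta y$ are polynomials in $x$, and $\delta\asymp\theta-x$ by (10).

Write $t_+=\max(t,0)$. For an indecomposable preprojective $A$, (11) and Lemma 3(1) give
$$h^0_{J(A^\vee,A^\vee)}=2\delta\,\bigl(r(A)y-d(A)\bigr)_+,\qquad h^1_{J(A^\vee,A^\vee)}=2\delta\,\bigl(d(A)-r(A)y\bigr)_+ .\tag{12}$$
The other rank functions of this object vanish.

## 5. Proofs of Theorem A and Corollary B

### The construction

Put
$$G=(P_0^\vee,P_0^\vee),\qquad B=P_3^\vee\boxtimes P_3\boxtimes P_3^\vee .$$
The module $B$ is projective and belongs to $\mathcal U$. By (5), $QB=(P_3^\vee,P_3^\vee)$.

For any left module $A$, consider the natural map
$$\phi_A:\ker\Bigl(\bigoplus_{i\geq1}A_i\to A_0\Bigr)\oplus A_3\to A_0,\qquad\bigl((u_i),u\bigr)\mapsto u_1+u_2+u .$$
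It is injective when $A$ is preprojective: apply (4) first to $\{1,2,3\}$ and then to $\{3,\dots,n\}$.

The source of $\phi_A$ is $\operatorname{Hom}(\tau^{-1}P_0\oplus P_3,A)$. By Yoneda's lemma, $\phi$ comes from a morphism $\tau(P_0^\vee)\oplus P_3^\vee\to P_0^\vee$. Taking two copies gives
$$(\phi',\phi''):\sigma G\oplus QB\to G.$$
Let $f:B\to JG$ be adjoint to $\phi''$. Let $\xi:JG\to JG[1]$ be adjoint to
$$(0,\phi'[1]):QJG=G\oplus\sigma G[1]\to G[1].$$

By (6), $JG$ has a projective resolution $\partial:\Pi^{-1}\to\Pi^0$. Represent $\xi$ by a map $\partial':\Pi^{-1}\to\Pi^0$, and lift $f$ to a map $B\to\Pi^0$, still denoted $f$. For $z\in\mathbb C$ define complexes in degrees $-1,0$:
$$F_z=\bigl[\Pi^{-1}\xrightarrow{\ \partial+z\partial'\ }\Pi^0\bigr],\qquad N_z=\bigl[\Pi^{-1}\oplus B\xrightarrow{\ (\partial+z\partial',\,zf)\ }\Pi^0\bigr].$$
They fit into a triangle $B\to F_z\to N_z$.

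**Lemma 5.** *For all but countably many $z$, the following hold.*

1. *$h^i_{R^kF_z}(x)\le h^i_{J\sigma^kG}(x)$ for all $i$, all $k\geq0$ and all $x$.*
2. *$q_aN_z\otimes_\Lambda A$ has cohomology only in degree $0$, for $a=1,2$ and every preprojective $A$.*

*Proof.* The objects $R^kF_z$ are the cones of a pencil of morphisms, and $R^kF_0\cong J\sigma^kG$ by (7). Given $k$ and $x$, fix $\alpha$ computing the generic ranks at $z=0$. Semicontinuity in $z$, and then in $\alpha$, proves the inequality for all but finitely many $z$. There are only countably many pairs $(k,x)$.

For assertion 2 it suffices to treat the countably many indecomposable preprojectives $A$. By (5), $q_a$ sends projective modules to projective modules. Thus $q_aN_z\otimes_\Lambda A$ is a complex of vector spaces in degrees $-1,0$, with differential of the form $D_0+zD_1$. Since $QN_0=G\oplus(\sigma G\oplus QB)[1]$, we have
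$$\ker D_0=\operatorname{Hom}(\tau^{-1}P_0\oplus P_3,A).$$
The counit gives a map $\operatorname{coker}D_0\to A_0$. By the definitions of $\xi$ and $f$, the composite
$$\ker D_0\xrightarrow{D_1}\operatorname{coker}D_0\to A_0$$
is $\phi_A$, up to signs on the two summands. It is therefore injective.

It follows that $D_0+zD_1$ is injective over $\mathbb C(z)$. Otherwise it would kill a polynomial vector $v_0+zv_1+\cdots$ with $v_0\ne0$, giving $D_0v_0=0$ and $D_1v_0\in\operatorname{im}D_0$. Hence it is injective for all but finitely many $z$. ∎

Fix such a $z$ and write $F=F_z$, $N=N_z$. Abbreviate $H^i(M(U,V,W))$ to $\mathbb H^i(M)$, taking $\alpha$ general for the finitely many objects in use.

Lemma 5(1) with $k=0$, together with (12) and constancy of the Euler characteristic, gives $h^0_F=2\delta y$. Since $\mathbb H^1(B)=0$, we obtain
$$h^0_N(x)=2\delta y-\nu(x),\qquad\nu(x):=b^{-6}\operatorname{rank}\bigl(\mathbb H^0(B)\to\mathbb H^0(F)\bigr).\tag{13}$$
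We estimate $\nu$ using the commutative square
$$\begin{array}{ccc}\mathbb H^0(B)&\longrightarrow&\mathbb H^0(F)\\ \downarrow&&\downarrow\\ \mathbb H^0(\Sigma_kB)&\longrightarrow&\mathbb H^0(\Sigma_kF).\end{array}$$

### The upper bound

Fix $x$, and choose $k$ with $\mu(\tau^{-k}P_0)>y$. By Lemma 5(1) and (12), $\mathbb H^0(R^kF)=0$. So the right vertical arrow is injective, and $\nu(x)\le h^0_{\Sigma_kB}(x)$. Now (8) and (12) give
$$\nu(x)\le2\delta\sum_{m\ge0}(r_my-d_m)_+ .\tag{14}$$

### The lower bound

Fix $k$, and take $x$ sufficiently close to $\theta$.

Proposition 2 gives $R^kB\in\mathcal U$, so $\mathbb H^1(R^kB)=0$ by Lemma 4. Thus the left vertical arrow is surjective.

By Lemma 3, $\tau^mU$ and $\tau^mW$ are preprojective modules for $0\le m<k$. Lemma 5(2) and (11) then show that $J\sigma^mQN(U,V,W)$ has cohomology only in degree $0$. By (8), $\mathbb H^{-1}(\Sigma_kN)=0$. Thus the bottom arrow is injective.

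Hence $\nu(x)\ge h^0_{\Sigma_kB}(x)$. By (12), all the layers of $\Sigma_kB$ have cohomology only in degree $0$ for $x$ near $\theta$. Therefore
$$\nu(x)\ge2\delta\sum_{m<k}(r_my-d_m)\qquad\text{for }x\text{ sufficiently close to }\theta.\tag{15}$$

### The asymptotics

Put
$$s=\mu_\infty-y,\qquad\eta(x)=\frac{\rho}{1-\rho}-\frac{\nu(x)}{2\delta(x)} .$$
By (3), $r_my-d_m=\rho^{m+1}-r_ms$. Thus (14) gives
$$\eta(x)\ge\sum_{m\ge0}\min(\rho^{m+1},\rho^{-m}s)\ge\rho\sqrt s .$$
For the last inequality, keep the single term with $\rho^{m+1}<\sqrt s\le\rho^m$.

On the other hand, (15) gives $\limsup_{x\uparrow\theta}\eta(x)\le\rho^{k+1}/(1-\rho)$ for every $k$. Hence $\eta(x)\to0$. By (13),
$$h^0_N(x)=2\delta\Bigl(y-\frac\rho{1-\rho}\Bigr)+2\delta\,\eta(x).$$
The first term is a polynomial in $x$. Since $\delta\asymp s\asymp\theta-x$, the second term is $o(\theta-x)$ and is at least $c(\theta-x)^{3/2}$ for some $c>0$. By continuity of rank functions, these estimates extend from our dense set of rational numbers to all real $x<\theta$ near $\theta$.

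### Passing to a vector bundle

Resolve $\widetilde N^\vee$ by sums of very negative powers of $L$, and dualize. This represents $\widetilde N$ by a bounded-below complex $(\mathcal E^\bullet,d^\bullet)$ of finite sums of bundles $L^l$ with $l>1-\theta$. Near $\theta$, the twists of these bundles have no higher cohomology, so
$$h^0_N=h^0_{\ker d^{-1}}+h^0_{\ker d^0}-h^0_{\mathcal E^{-1}}.$$
The last term is polynomial there.

Choose a surjection $(L^{-l})^{\oplus k}\to\mathcal E^0\oplus\mathcal E^1$ with $l>\theta+1$. Together with $d^{-1}\oplus d^0$, it defines a surjection
$$\mathcal E^{-1}\oplus\mathcal E^0\oplus(L^{-l})^{\oplus k}\to\mathcal E^0\oplus\mathcal E^1 .$$
Its kernel $\mathcal V$ is a vector bundle. The added summand has no sections for twists near $\theta$, so there $h^0_{\mathcal V}=h^0_{\ker d^{-1}}+h^0_{\ker d^0}$. This proves Theorem A. ∎

### Proof of Corollary B

*Part 1.* By Poincaré reducibility, $X'$ contains three mutually $H$-orthogonal elliptic curves. Replacing them by étale covers, we obtain a finite homomorphism $\pi:X=E_1\times E_2\times E_3\to X'$ with $\pi^*H\equiv dL$ for some integer $d>0$.

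For any coherent sheaf $\mathcal V$ on $X$,
$$h^0_{\pi_*\mathcal V,H}(x)=h^0_{\mathcal V,L}(dx).$$
This follows from the projection formula: $\pi^*$ is surjective on $\mathrm{Pic}^0$, and $[b]^*\pi^*[b]_*H^{ab}$ is a sum of line bundles of class $abdL$. Theorem A at $d\theta$ now gives the required sheaf.

By [Po2, Proposition 3.5(i)], if $\mathcal U_{\theta H}$ is the aisle of a bounded t-structure, then every cohomological rank function on $(X',H)$ is polynomial on a left neighbourhood of $-\theta$. The sheaf just constructed for $-\theta$ contradicts this.

*Part 2.* We may assume that $\mathcal V$ has rank $r\ge2$. Let $\pi:\mathbb P(\mathcal V)\to X$ be the projective bundle with $\pi_*\mathcal O(1)=\mathcal V$. For $l\gg0$, let $Y$ be a smooth complete intersection of $r-1$ divisors in $|\mathcal O(2)\otimes\pi^*L^l|$. It is a threefold that surjects onto $X$.

By the Koszul resolution, the cone of $\mathcal V\to R\pi_*\mathcal O_Y(1)$ is an iterated extension of objects
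$$\mathcal W_j\otimes L^{-jl}[j-r+1],\qquad1\le j<r,$$
where the bundles $\mathcal W_j=R^{r-1}\pi_*\mathcal O(1-2j)$ do not depend on $l$. By Serre duality and Serre vanishing [JP, §2], for $l\gg0$ these objects have rank functions only in degrees $\ge3$ near $\theta$. Hence the continuous rank function $h^0_{\pi_*\mathcal O_Y(1)}$ equals $h^0_{\mathcal V}$ near $\theta$. ∎

## 6. Proof of Theorem C

The finite-order case is due to Okuda [Ok, §6]. Assume that $\lambda$ has infinite order, and represent it by a bicharacter.

In logarithmic coordinates, sections of $\mathcal O_{\mathsf T_\lambda}$ over an open box in $\mathbb R^g$ are Laurent series $\sum a_mt^m$ converging when $\log|t|$ lies in the box. The product is $t^mt^{m'}=\lambda(m,m')t^{m+m'}$. For a compact box $K$, let $\mathsf A_K$ be the Banach algebra of series with finite norm
$$\sum_m|a_m|\max_{y\in K}e^{m\cdot y}.$$
Write $\mathsf A_r$ and $\|\cdot\|_r$ when $K=[-r,r]^g$. The stalk at $0$ is $\bigcup_{r>0}\mathsf A_r$. It embeds in the twisted group $C^*$-algebra, which has the faithful trace $\operatorname{tr}a=a_0$.

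After renumbering, $t_1t_2=e^{2\pi i\vartheta}t_2t_1$ with $\vartheta$ irrational. The next lemma concerns series in these two variables only. It is an instance of Bost's Oka principle [Bo]; we give a direct proof.

**Lemma 6.** *Let $0<r<r'$, let $e\in\mathsf A_{r'}$ be a nonzero idempotent, and let $\kappa>0$. There is an idempotent $f\in e\mathsf A_re$ with $0<\operatorname{tr}f<\kappa$.*

*Proof.* By Rieffel [Ri], finitely generated projective modules over the irrational rotation algebra $C^*_\vartheta$ are classified by their trace, which takes every positive value in $\mathbb Z+\vartheta\mathbb Z$. So there is a suitable idempotent in $eC^*_\vartheta e$. Approximate it by $a=exe$, with $x$ a Laurent polynomial. The Riesz idempotent $f$ of $a$ near $1$ has the same trace.

Put $\alpha_z(t^m)=\exp(m\cdot z)t^m$. The Riesz idempotent of $\alpha_z(a)$ is holomorphic and periodic in a strip around $i\mathbb R^2$, and it equals $\alpha_z(f)$ on $i\mathbb R^2$. Therefore the coefficients of $f$ decay exponentially. Thus $f\in e\mathsf A_se$ for some $0<s\le r$.

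We now enlarge the box. Choose $0<\varepsilon<\min(s,r'-r)$ such that
$$w_v=e\,\alpha_{-v}(e)+(1-e)(1-\alpha_{-v}(e))$$
is invertible in $\mathsf A_r$ for all real $v$ with $|v|\le\varepsilon$. Suppose that $f\in e\mathsf A_Ke$, where $[-s,s]^2\subset K\subset[-r,r]^2$. Let $v$ be parallel to an axis, with $|v|\le\varepsilon$ and $K'=K+v\subset[-r,r]^2$. Then
$$f_v=w_v\alpha_{-v}(f)w_v^{-1}\in e\mathsf A_{K'}e.$$
The idempotents $f_{cv}$, for $0\le c\le1$, form a continuous path in $e\mathsf A_{K\cap K'}e$. So $f_v=ufu^{-1}$, where $u$ is a product of exponentials in that algebra.

Splitting series according to the sign of $m\cdot v$ gives $\mathsf A_{K\cap K'}=\mathsf A_{K'}+\mathsf A_K$. Thus the map
$$e\mathsf A_{K'}e\times e\mathsf A_Ke\to e\mathsf A_{K\cap K'}e,\qquad(x',x)\mapsto\exp(x')\exp(x),$$
has surjective derivative at zero. By the Lyusternik–Graves theorem, its image contains a neighbourhood of the unit. Since $e\mathsf A_Ke$ is dense, $u$ can be approximated by products of exponentials from $e\mathsf A_Ke$. It follows that $u=u'u''$, with $u'$ invertible in $e\mathsf A_{K'}e$ and $u''$ invertible in $e\mathsf A_Ke$.

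The idempotent $u'^{-1}f_vu'=u''fu''^{-1}$ then belongs to $e\mathsf A_{K\cup K'}e$ and has the same trace as $f$. Finitely many such steps reach $[-r,r]^2$. ∎

We return to $g$ variables. Suppose that $a=fa$ for an idempotent $f$ of trace at most $\kappa$. The range projection of $f$ has the same trace as $f$, so
$$\sum_m|a_m|^2=\operatorname{tr}(aa^*)\le\kappa\|a\|_r^2.$$
Writing $|m|$ for the $\ell^1$-norm, we obtain
$$\|a\|_{r/2}\le\omega(r,\kappa)\|a\|_r,\qquad\omega(r,\kappa)=\sum_m\min\bigl(\sqrt\kappa,e^{-r|m|}\bigr)e^{r|m|/2}.\tag{16}$$
For fixed $r$, dominated convergence gives $\omega(r,\kappa)\to0$ as $\kappa\to0$.

Apply Lemma 6 repeatedly, with radii decreasing to $1$. We obtain nonzero idempotents
$$1=e_1>f_1>e_2>f_2>\cdots\quad\text{in }\mathsf A_1,$$
where $e>f$ means $ef=fe=f\ne e$. Since $f_k$ is chosen after $e_k$, we can arrange that
$$\|e_k\|_1\,\omega(1/j,\operatorname{tr}f_k)\le1/k\qquad(1\le j\le k).\tag{17}$$

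The idempotents $p_k=e_k-f_k$ are mutually orthogonal. Choose $\gamma_k>0$ such that $h=\sum\gamma_kp_k$ converges in $\mathsf A_1$. Left multiplication by $h$ is an endomorphism of the right module $\mathcal O_{\mathsf T_\lambda}$ near $0$. Since $p_kh=\gamma_kp_k$, the stalk of its kernel is
$$I=\{a:p_ka=0\text{ for all }k\}.$$
We have $e_kI\subset I$, and $e_ka=f_ka$ for $a\in I$. Also $e_kI$ contains the nonzero element $f_k-e_{k+1}$.

Suppose that $I$ is generated by $a_1,\dots,a_N\in\mathsf A_r$, where $r=1/j$. Put $s=r/2$. As $s'$ runs through $s,s/2,s/3,\dots$, the projections of the Banach spaces
$$\Bigl\{(a,b)\in(I\cap\mathsf A_s)\times\mathsf A_{s'}^N:\ a=\sum_i a_ib_i\Bigr\}$$
cover the Banach space $I\cap\mathsf A_s$. By the Baire and open mapping theorems, there are $s'\le s$ and $C>0$ such that every $a\in I\cap\mathsf A_s$ can be written as
$$a=\sum_i a_ib_i,\qquad\sum_i\|b_i\|_{s'}\le C\|a\|_s .$$

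Fix $k\ge j$. Let $M\in(0,1]$ be the supremum of $\|a\|_{s'}/\|a\|_s$ over nonzero $a\in e_kI\cap\mathsf A_s$. For such $a$ we have $a=\sum(e_ka_i)b_i$, and each $e_ka_i$ also lies in $e_kI\cap\mathsf A_s$. Hence
$$\|a\|_{s'}\le CM\max_i\|e_ka_i\|_s\,\|a\|_s .$$
Take the supremum over $a$ and cancel $M$. Since $e_ka_i=f_ka_i$, (16) and (17) give
$$1\le C\max_i\|e_ka_i\|_s\le\frac Ck\max_i\|a_i\|_r .$$
This fails for large $k$. So $I$ is not finitely generated, and $\mathcal O_{\mathsf T_\lambda}$ is not coherent. ∎
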